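# Effective bounds for the number of exceptional primes of elliptic curves over number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every number field $K$, we bound in terms of $K$ alone the number of primes $p\equiv1\bmod 4$ at which the Galois representation of a non-CM elliptic curve over $K$ is not surjective.

**Contents.** 1. Presentation of the results. 2. Characters of Cartan normalizers. 3. Heights on modular curves and their products. 4. Traces of points of large height. 5. The Heegner point. 6. Height bounds.

## 1. Presentation of the results.

### 1.1 Introduction.

Let $E$ be an elliptic curve without complex multiplication over a number field $K$. Call a prime $p$ *exceptional* if the image of $G_K$ in $\mathrm{GL}(E[p])$ does not contain $\mathrm{SL}_2(\mathbf F_p)$. For $p$ unramified in $K$, this means that the representation is not surjective. Serre proved that there are finitely many exceptional primes and asked for a bound independent of $E$ [Serre 72].

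For primes coming from a rational torsion point, this is the theorem of Mazur, Kamienny and Merel ([Merel 96], with an effective form for prime powers in [Parent 99]). Over $\mathbf Q$, [Mazur 78] and [Bilu-Parent 11] leave only normalizers of non-split Cartan subgroups. In that case, to my knowledge, even the *number* of exceptional primes has been bounded only in terms of the curve ([Le Fourn 16], [Furio 24]).

The purpose of this paper is to bound that number uniformly and unconditionally over every number field, apart from the non-split primes congruent to $3$ modulo $4$ (Corollary 1.8). This falls short of Serre's question: it leaves those primes aside, and it does not bound the size of the others.

A full answer follows from the Bombieri–Lang conjecture [Turcas 26]. That paper also reports a December 2026 announcement by Alpöge, without released proofs, of both the conjecture and a full answer. This would contain Corollary 1.8. Nothing from it is used here.

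### 1.2 Outline of the proof.

The letter $c$ and all implied constants are effective, and absolute unless indicated. The value of $c$ may change from line to line. We write $h$ for the absolute Weil height of the $j$-invariant.

Our starting point is known ([Serre 72], [Mazur 77] for the first part; [Masser-Wüstholz 93], [Le Fourn 16, Theorem 5.2] for the second).

**Proposition 1.3.** *Let $d=[K:\mathbf Q]$.*

1. *If $p>p_0(d)$ is exceptional, the image of $G_K$ lies in a Borel subgroup or in the normalizer of a split or non-split Cartan subgroup. We speak of Borel, split and non-split type.*
2. *For a set $S$ of such primes, $\prod_{p\in S}p\le\big(c\,d\,2^{|S|}(1+h(E))\big)^c$.*

It is therefore enough to bound $h(E)$ by a power of the product of a bounded number of exceptional primes. The three types persist under extension of $K$, so assume from now on that $K$ is Galois over $\mathbf Q$, of degree $d$.

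Let $N$ be a product of $r$ distinct primes congruent to $1$ modulo $4$. The curve $X_{ns}(N)$ classifies elliptic curves with embeddings $\iota_p:\mathbf F_{p^2}\to\mathrm{End}(E[p])$ for $p\mid N$. The group $W=(\mathbf Z/2)^r$ acts by conjugating the $\iota_p$. Let $w_N$ conjugate all of them, and put
$$X_N=X_{ns}(N)/w_N .$$

Let $X$ be $X_0(p)$ or $X_N$. For $m$ prime to the level, let $Z_m$ be the correspondence of cyclic $m$-isogenies on $X$. On $X_0(p)$, also put $Z_{pm}=w_pZ_m$. A point $x\in X(K)$ with underlying non-CM curve $E$ is called *admissible* in the following cases:

- $X=X_0(p)$, and no isogeny from $E$ to a Galois conjugate has degree $p$ times a square;
- $X=X_N$, and every conjugate of $x$ whose curve is isogenous to $E$ lies in some $Z_m(x)$.

**Lemma 1.4.** *Let $E/K$ be non-CM.*

1. *The first condition fails for at most $\log_2d$ primes $p$.*
2. *The primes $p>p_0(d)$ of non-split type with $p\equiv1\bmod4$ fall into at most $Q$ classes, where $Q$ depends only on $d$ and the $2$-rank of the class group of $K$. If the prime factors of $N$ lie in one class, then $E$ underlies an admissible point of $X_N(K)$.*

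This is proved in Section 2.

Let $n$ be the degree of $j:X\to\mathbf P^1$, let $g$ be the genus and $J$ the Jacobian, and put $\mathfrak h(x)=h(x)/n$. Let $[x]\in J(\overline{\mathbf Q})\otimes\mathbf R$ be the class of $x$ minus a cusp; by Manin–Drinfeld the choice of cusp does not matter.

Normalize the Néron–Tate form $|\cdot|^2$ as the negative of the arithmetic self-intersection. The space $J(\overline{\mathbf Q})\otimes\mathbf R$ is an orthogonal sum of Hecke eigenspaces, indexed by newforms $f$. We write $v_f$ for the components of a vector $v$.

Section 4 shows that the trace of a point of large height is large in most spectral directions.

**Theorem 1.5.** *Let $n\ge n_0(d)$ and let $x\in X(K)$ be admissible. After replacing $x$ by a suitable isogenous point of $X(K)$, the following holds. Suppose $h(x)\ge n^c$, and put $D=\sum_{\sigma\in\mathrm{Gal}(K/\mathbf Q)}[\sigma x]$. For a suitable $\eta(d)>0$, and all $T_f\ge0$ with $\max T_f\le\eta(d)\sum T_f$,*
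$$\sum_fT_f|D_f|^2\ \ge\ d^{-4}\,\mathfrak h(x)\sum_fT_f .$$

On $X_0(p)$ this contradicts the finiteness of the Mordell–Weil group of the winding quotient. On $X_N$ every $L$-function vanishes at the centre, so we use the factors of rank one instead.

Write $N=\mathfrak n\bar{\mathfrak n}$ in $\mathbf Z[2i]$, and let
$$E_0=\mathbf C/\mathbf Z[2i],\qquad y=(E_0,E_0[\mathfrak n^2])\in X_0(N^2).$$
Let $\mathcal F$ be the set of newforms of level $N^2$ fixed by $w_{N^2}$. Let $\mu_f$ be the probability measure on $X_0(N^2)(\mathbf C)$ proportional to $|f(\tau)\,d\tau|^2$. Write $y_f=[y]_f$. Section 5 proves:

**Theorem 1.6.** *Suppose that $r\ge3$ and that the prime factors of $N$ exceed $cr$.*

1. *For $f\in\mathcal F$, the vector $y_f$ is rational. If it is nonzero, it spans the $f$-part of $J_0(N^2)(\mathbf Q)\otimes\mathbf R$.*
2. *For $f\in\mathcal F$, $|y_f|^2\ll N^{-1/2}$.*
3. *$\sum_{f\in\mathcal F}|y_f|^2\ge\frac14\log N$.*
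4. *For $f\in\mathcal F$, $\int\log^+|j|\,d\mu_f\ll\log N$.*

Thus a large point $x$ is strongly correlated with a Hecke transform of $y$. Vojta's method excludes this when the height of $y$ is large enough. Parts 3 and 4 show that it falls short by at most a bounded factor, and the $2^{r-1}$ translates of the pair $(y,x)$ make up that factor. Section 6 deduces:

**Proposition 1.7.** *There are $r=O(\log 2d)$ and $p_0(d)$ with the following property. Let $X=X_0(p)$ with $p>p_0(d)$, or $X=X_N$ with $N$ a product of $r$ primes greater than $p_0(d)$. Then every admissible $x\in X(K)$ satisfies $h(x)\le n^c$.*

**Corollary 1.8.** *For every number field $K$ there is an effectively computable $C(K)$ such that, for every non-CM elliptic curve $E/K$:*

1. *the representation on $E[p]$ is surjective for all but at most $C(K)$ primes $p\equiv1\bmod4$;*
2. *all but at most $C(K)$ of the non-surjective primes are congruent to $3$ modulo $4$ and of non-split type.*

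**Proof.** Take $p_0$ large in terms of $d$. List as $p_1<\dots<p_s$ the primes above $p_0$ that are of Borel or split type, or of non-split type and congruent to $1$ modulo $4$. Put $s_0=\lfloor\log_2d\rfloor+1+Qr$, and suppose $s\ge s_0$.

A prime of Borel or split type gives a point of $X_0(p)$ over a Galois field of degree at most $2^dd$. By Lemma 1.4, the first $s_0$ primes therefore provide an admissible point on some $X_0(p)$ or $X_N$. Proposition 1.7 gives $h(E)\le p_{s_0}^{cr}$. Proposition 1.3 then gives
$$p_{s_0}^{\,s-s_0}\le(c\,d\,2^sp_{s_0}^{cr})^c,$$
so $s\ll s_0$. It remains to add the primes below $p_0$ and those ramified in $K$. $\square$

**Remarks.** Proposition 1.7 also gives an effective Mordell theorem. If $N$ is a product of $Qr$ large primes congruent to $1$ modulo $4$, the non-CM points of $Y_{ns}^+(N)(K)$ have height at most $N^c$.

Bounding the height with a few primes and the remaining primes by isogeny estimates comes from [Bilu-Parent 08], which treats split primes over $\mathbf Q$. Using an explicit small solution together with its symmetries is Bombieri's Thue–Siegel principle [Bombieri 82, 93]. Section 6 follows [Vojta 91], with Yuan's inequality in place of Riemann–Roch, as in [Yuan 25].

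## 2. Characters of Cartan normalizers.

We prove Lemma 1.4. Let $\Gamma_E\subset G_{\mathbf Q}$ consist of the $\sigma$ for which $\sigma E$ is isogenous to $E$. It contains $G_K$ as a normal subgroup of index at most $d$. Let $\phi_\sigma:\sigma E\to E$ be the cyclic isogeny, which is unique up to sign.

The map $\sigma\mapsto\deg\phi_\sigma$ is a homomorphism $\Gamma_E/G_K\to\mathbf Q^*/\mathbf Q^{*2}$. This proves the first assertion.

Now let $p\equiv1\bmod4$ be large and of non-split type. Let $\varepsilon_p:G_K\to\{\pm1\}$ be the character given by the normalizer modulo the Cartan subgroup.

**First step: ramification.** Let $v\nmid6p$. If the reduction at $v$ is potentially multiplicative, inertia acts by scalars, because the normalizer has order prime to $p$.

Otherwise inertia acts through a cyclic subgroup of $\mathrm{SL}_2(\mathbf F_p)$ of order $e_v\in\{1,2,3,4,6\}$, independent of $p$. If $e_v\neq4$, this subgroup lies in the Cartan subgroup. If $e_v=4$, a generator has the distinct eigenvalues $\pm\sqrt{-1}\in\mathbf F_p$, so it does not. Thus $\varepsilon_p$ has the same restriction to inertia at $v$ for all our primes $p$.

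Let $v\mid p$. By [Serre 72, §1], the projective image of inertia contains an element of order greater than $2$. This image is tame, hence cyclic, so $\varepsilon_p$ is unramified at $v$.

The reduction at $v$ cannot be potentially ordinary. If it were, some element would have eigenvalues in $\mathbf F_p$ with ratio different from $\pm1$. Since $j=1728$ is ordinary when $p\equiv1\bmod4$, the case $e_v=4$ does not occur at $v$.

Consequently every product $\varepsilon_p\varepsilon_q$ is unramified outside $6\infty$. The number of such characters is bounded in terms of $d$ and the $2$-rank of the class group.

**Second step: conjugates.** The module $E[p]$ is irreducible, so $p\nmid\deg\phi_\sigma$. The maps $\phi_\sigma\circ\sigma$ extend the projective representation to $\Gamma_E$.

The Cartan subgroup is determined by any element of projective order greater than $2$ in the image of $G_K$. It is therefore normalized by $\Gamma_E$, and $\varepsilon_p$ extends to $\Gamma_E$. A character of $G_K$ has at most $d$ extensions.

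Class the primes by these extended characters. For $p$ in one class, $\phi_\sigma$ carries $(\sigma\iota_p)_p$ either to $(\iota_p)_p$ or to its transform by $w_N$. The resulting point of $X_N$ is therefore $K$-rational and admissible. $\square$

## 3. Heights on modular curves and their products.

### 3.1 Recollections.

In this section $X$ is any geometrically connected modular curve over $\mathbf Q$, of level $M\ge2$. We use adelic line bundles [Zhang 95], with heights, intersection numbers and sums over places normalized by the degree of the ground field.

Let $H$ be the pull-back by $j$ of $\mathcal O(1)$ with its Weil metric. It is nef of degree $n$, and $H^2=0$. For $L$ of degree zero, the arithmetic Hodge index theorem gives $L^2\le-|L|^2$ [Yuan-Zhang 17]. In particular, Cauchy–Schwarz holds in degree zero.

A *quadratic bundle* is the canonically metrized bundle with height $|\varphi[z]|^2$ on a modular curve, or $|\varphi[z]+\varphi'[x]|^2$ on a product of two. Here $\varphi,\varphi'$ are homomorphisms of Jacobians. Quadratic bundles are nef. For $\varphi=1$ we get a bundle $\Theta$ of degree $2g$.

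We allow real coefficients. Whenever sections are taken, the coefficients are first replaced by close rational ones.

**Lemma 3.2.** *Let $j_0=j(z)\notin\{0,1728,\infty\}$. There are radii $r_v\le1$, almost all equal to $1$, such that $j$ splits over the discs $|j-j_0|_v<r_v$ (over $|j-j_0|_v<2r_v$ if $v\mid\infty$), and*
$$R(z):=\sum_v\log(1/r_v)\ll h(z)+\log M .$$

**Proof.** At infinite places take $r_v=\frac12\min(1,|j_0|_v,|j_0-1728|_v)$.

Let $\Delta$ be the discriminant at $j_0$ of the family
$$Y^2=X^3+3j(1728-j)X+2j(1728-j)^2 .$$
At finite places take $r_v=\min(1,|\Delta|_v)\,|M|_v^2$. If $|j_0|_v>1$, an $M$-th root of the Tate parameter is analytic on this disc, which suffices.

Otherwise, a constant change of coordinates over $\mathbf C_v$ makes the family smooth over $\mathcal O_{\mathbf C_v}[[t]]$, where $t=(j-j_0)/\Delta$. Lift an $M$-torsion point at $t=0$ to a section $P$. Then $MP$ lies in the formal group, with parameter divisible by $t$. It can be divided by $M$ there when $|t|<|M|_v^2$, using the logarithm if $v\mid M$. So the torsion point extends to an analytic torsion section. $\square$

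Let $U_v$ be the lift of this disc through $z$. At a finite place, a map from an open polydisc to an abelian variety has constant reduction and tropicalization. Quadratic bundles and $H$ therefore have trivializations of constant norm on products of the $U_v$.

At an infinite place, the curvature of a quadratic bundle of degree $\delta$ is $\sum|\omega_i|^2$, with $\omega_i$ holomorphic. The mean value inequality on the doubled disc bounds its density by $O(\delta)$ in the coordinate $(j-j_0)/r_v$. It also gives a trivialization whose log-norm varies by $O(\delta)$. The same holds on products.

**Lemma 3.3.** *Let $A$ be a quadratic bundle of degree $\delta$ on $X$, and let $z$ be as above. Then:*

1. *$A\cdot H=\int_{X(\mathbf C)}\log^+|j|\,c_1(A)\ll\delta M$, and $0\le A^2\le2\delta\,(A\cdot H)/n$;*
2. *$|[z]|^2\ll h(z)+\log M$;*
3. *$|h_A(z)-\delta\,\mathfrak h(z)|\ll\delta M\sqrt{1+h(z)}$.*

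**Proof.** Compute $A\cdot H$ with the divisor $j^*\infty$. The cusps have $A$-height zero. At finite places the region $|j|>1$ is a union of open discs, which carry no curvature. This gives the equality. The estimate follows by Fourier expansion, since the cusps have width at most $M$. The bound for $A^2$ is the Hodge inequality for $L=A-\delta H/n$.

Give $z$ the Green functions $\log^+(r_v/|j-j_0|_v)$ on $U_v$, extended by zero. The resulting adelic divisor $\bar z$ satisfies
$$\bar z^2=-R(z),\qquad H\cdot\bar z=h(z)+O(1),\qquad A\cdot\bar z=h_A(z)+O(\delta).$$
Hence $-(\bar z-H/n)^2\ll h(z)+\log M$, which gives 2. Cauchy–Schwarz for $L\cdot(\bar z-H/n)$ gives 3. $\square$

### 3.4 A slope inequality.

Let $Y=X_1\times X_2$, with fibre classes $F_1=\mathrm{pt}\times X_2$ and $F_2=X_1\times\mathrm{pt}$. Let $H_1,H_2$ be the pull-backs of $H$.

Let $Z\subset Y$ be an irreducible curve of degrees $a,b>0$ over $X_1,X_2$. Write $Z\equiv bF_1+aF_2+Z_0$. Adjunction and Hurwitz's formula for $Z\to X_2$ give $Z^2\ge-2g_1a$, that is,
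$$-Z_0^2\le2a(b+g_1).\tag{1}$$

A quadratic bundle on $Y$ whose homomorphisms have norm $O(1)$ is dominated, with nef difference, by a bounded multiple of $\Theta_1+\Theta_2$. By Lemma 3.3, triple intersections of such bundles and the $H_i$ are therefore bounded by a fixed power of $M_1M_2$.

**Proposition 3.5.** *Let $V=A-B$, where $A,B$ are nonnegative combinations of quadratic bundles and the $H_i$. Let $\delta=(A+B)\cdot(F_1+F_2)$. Take points $(z_i,x_i)$, $1\le i\le s$, with the $x_i$ distinct and no coordinate above $0,1728,\infty$. Take $\tau_1,\tau_2,\Gamma,\mu>0$, and suppose that:*

1. *for some effective $\mathbf Q$-divisor $\mathcal N$ avoiding these points, $V-\mathcal N-s\tau_2F_2$ is ample and $\tau_1<(V-\mathcal N)\cdot F_2$;*
2. *$h_V(z_i,x_i)+\tau_1R(z_i)+\tau_2R(x_i)+c\delta\le-\Gamma$ for all $i$;*
3. *the points with $h_V\le\mu$ are Zariski dense.*

*Then, with $\mathrm{vol}$ the geometric volume,*
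$$s\,\tau_1\tau_2\,\Gamma\le\tfrac12\mathrm{vol}(V)\,\mu-\tfrac16(A^3-3A^2B).$$

**Proof.** Let $m$ be large and divisible. At each point, consider the Taylor coefficients of orders $a<m\tau_1$ and $b<m\tau_2$ in the two $j$-coordinates.

These are independent linear forms on $H^0(Y,mV)$. Indeed, by Serre vanishing, sections of $m(V-\mathcal N)$ restrict surjectively to the $m\tau_2$-fold thickenings of the fibres $X_1\times x_i$. On those thickenings the degree condition separates $m\tau_1$-jets at $z_i$.

Order these forms lexicographically. Complete them to a basis of the dual space by evaluations at points with $h_V\le\mu$.

On the kernel of its predecessors, each Taylor coefficient is independent of the local trivialization. Cauchy's inequalities on the discs of Lemma 3.2 and hypothesis 2 show that its local log-norms have sum at most $-m\Gamma$. For an evaluation, the sum is at most $m\mu$.

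Replacing supremum norms by hermitian norms costs $O(m^2\log m)$. The slope inequality [Bost 96] therefore bounds the arithmetic Euler characteristic:
$$\chi(mV)\le m^3\big(-s\tau_1\tau_2\Gamma+\tfrac12\mathrm{vol}(V)\mu\big)+o(m^3).$$
For nef $A$ and $B$, Yuan's inequality [Yuan 08, Theorem 2.2] states that $\chi(mV)\ge\frac16m^3(A^3-3A^2B)+o(m^3)$. $\square$

## 4. Traces of points of large height.

### 4.1 The Jacobians.

From now on $X=X_0(p)$ or $X_N$, with $n$ large. We use Chen's isogeny in its group-theoretic form ([Chen 98], [de Smit-Edixhoven 00]).

For $\mathrm{GL}_2(\mathbf F_p)$, the permutation representation attached to a split Cartan subgroup is that of a non-split one plus two Steinberg representations. For the normalizers, the difference is one Steinberg representation. Apply this at each $p\mid N$, identifying $X_0(N^2)$ with the split Cartan curve and $W$ with its Atkin–Lehner group.

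We find that the Jacobian of $X_N$ is isogenous over $\mathbf Q$ to the $w_N$-invariant part of $\prod_{M\mid N}J_0(M^2)^{\rm new}$. The isogeny respects $W$ and the Hecke operators prime to $N$.

For both kinds of $X$, each newform thus occurs at most once, has trivial character, and has odd level. None has CM. For $X_N$ this is because no imaginary quadratic field is unramified outside $N$.

A *modular correspondence* is the image in $X\times X$ of the graph of an element of $\mathrm{PGL}_2^+(\mathbf Q)$. A pair of non-CM points lies on at most one. Call the correspondence *small* if its degree is less than $n/3000$.

**Lemma 4.2.** *An irreducible curve $Z\subset X\times X$ which is not a fibre, and has degree $a<n/3000$ over the first factor, is a modular correspondence.*

**Proof.** Suppose that two of the newforms have Galois representations which are isomorphic on an open subgroup. They are then twists of one another [Ribet 80], by a character of order at most $2$ which is unramified at $2$. Hence $S=T_2^2$ commutes with $\mathrm{End}(J_{\overline{\mathbf Q}})$, and in particular with $Z$.

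For any $z,z'$, the divisors $ZS(z)+SZ(z')$ and $SZ(z)+ZS(z')$ are then linearly equivalent, of degree $18a$. The gonality of $X$ is at least $7n/800$ [Abramovich 96], so they are equal. Taking $z$ generic gives $ZS=SZ$ as correspondences.

Let $\lambda$ be the ratio of the two hyperbolic metrics pulled back to $Z$. For a bounded continuous function $\psi$, put
$$\Psi(z)=\sum_{(z,z')\in Z}\psi(\lambda(z,z')).$$
Since $S$ is locally isometric, $ZS=SZ$ gives $S\Psi=9\Psi$. On the orthogonal complement of the constants, $T_2$ has norm less than $3$. So $\Psi$ is constant.

As $\psi$ is arbitrary, $\lambda$ is constant, and comparing curvatures gives $\lambda=1$. Thus $Z$ is the image of the graph of an isometry of the upper half-plane. This isometry commensurates $\mathrm{PSL}_2(\mathbf Z)$, so it is rational. $\square$

For a Hecke operator $T$ with real eigenvalues $T_f$, put $\|T\|^2=\sum T_f^2$.

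**Proposition 4.3.** *Let $h(x)=h(x')\ge n^c$, and suppose that $(x,x')$ lies on no small modular correspondence. Then*
$$\langle T[x],[x']\rangle\ge-1400\,\|T\|\,\mathfrak h(x).$$

**Proof.** Take $\|T\|=1$, $\epsilon=1/200$ and $\mathfrak h=\mathfrak h(x)$. Let $P$ be the difference of quadratic bundles with height $\langle T[\cdot],[\cdot]\rangle$. Geometrically, $P\cdot F_i=0$ and $P^2=-2$.

Let $F_1+F_2+\epsilon P=\mathcal P+\mathcal N$ be the Zariski decomposition. Write $\mathcal P\equiv a_1F_1+a_2F_2+\mathcal P_0$, with $\mathcal P_0$ orthogonal to the fibres. We have $0\le a_i\le1$ and $\mathcal P^2\ge2-2\epsilon^2$. Hence $a_i\ge1-\epsilon^2$ and $-\mathcal P_0^2\le2\epsilon^2$.

A component $Z$ of $\mathcal N$ is not a fibre. By (1),
$$0=\mathcal P\cdot Z\ge(1-\epsilon^2)(a+b)-2\epsilon\sqrt{a(b+g)} .$$
Since $g\le n$, this forces $a+b<n/3000$. By Lemma 4.2, $\mathcal N$ avoids $(x,x')$.

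Suppose the conclusion fails. Then $V=2(H_1+H_2)/n+\epsilon P$ has height at most $-3\mathfrak h$ at $(x,x')$. Apply Proposition 3.5 with
$$s=1,\qquad\tau_1=\tau_2=1/(cn),\qquad\Gamma=\mathfrak h .$$
Points whose $j$-coordinates are roots of unity allow $\mu\ll\log n$, by Lemma 3.3. We obtain $\mathfrak h\le n^{O(1)}$, contrary to the hypothesis. $\square$

### 4.4 Proof of Theorem 1.5.

**First step: centring**, as in [Elkies 04]. The set $\bigcup_mZ_m(x)$ is a restricted product of trees, one for each prime $\ell$ not dividing the level. For $X_0(p)$ there is also a single edge at $p$. Two points are related by $Z_m$ when their distance in the factor at $\ell$ is $v_\ell(m)$ for every $\ell$.

The stabilizer $\Gamma_x\subset G_{\mathbf Q}$ of this set acts on each tree. The projection of the finite orbit $\Gamma_xx$ has a centre, which is a vertex or an edge. The group $G_K$ fixes this centre pointwise.

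Replace $x$ by a point all of whose coordinates are central vertices. It is still $K$-rational and admissible. For $\sigma\in\Gamma_x$ we now have $\sigma x\in Z_{m_\sigma}(x)$ with $m_\sigma$ squarefree.

The map $\sigma\mapsto m_\sigma$ is a homomorphism onto a subgroup $U\subset\mathbf Q^*/\mathbf Q^{*2}$ of order $2^k\le d$. For $X_0(p)$, admissibility gives $p\notin U$.

**Second step: positivity.** For squarefree $m$, let $\varphi_f(m)$ be the eigenvalue of $Z_m$ on $f$ divided by $\deg Z_m$. It is multiplicative. Weil's bound gives
$$|\varphi_f(m)|\ll(\deg Z_m)^{-1/3},$$
and $|\varphi_f(\ell)|\le\theta:=2\sqrt2/3$ for $\ell$ not dividing the level.

Take independent random signs $\xi_\ell$ with means $\varphi_f(\ell)$. Then
$$\sum_{m\in U}\varphi_f(m)=2^k\,\mathrm{Prob}\Big(\prod_{\ell\mid m}\xi_\ell=1\text{ for all }m\in U\Big).$$
Choose $k$ primes, not dividing the level, whose valuations are coordinates on $U$. Whatever the other signs are, exactly one choice of these $k$ signs realizes the event. Hence
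$$\sum_{m\in U}\varphi_f(m)\ge(1-\theta)^k\ge d^{-5}.\tag{2}$$

**Third step: summation.** Put $\mathfrak h=\mathfrak h(x)$. If $\sigma\in\Gamma_x$ and $Z_{m_\sigma}$ is small, apply Lemma 3.3(3) on the modular curve $Z_{m_\sigma}$. Since $h(x)\ge n^c$, it gives
$$\langle T[x],[\sigma x]\rangle=2\mathfrak h\sum_fT_f\varphi_f(m_\sigma)+O(\|T\|\mathfrak h).$$

For every other $\sigma$, the pair $(x,\sigma x)$ lies on no small modular correspondence. On $X_N$ this follows from admissibility. On $X_0(p)$ it holds because modular correspondences other than the $Z_m$ have degree divisible by $p$. Proposition 4.3 applies to these pairs.

The terms of (2) for which $Z_m$ is not small are $O(n^{-1/3})$. Summing over $\mathrm{Gal}(K/\mathbf Q)$, we get
$$\langle TD,D\rangle\ge d\,\mathfrak h\Big(2d^{-5}\sum T_f-cd\,\|T\|-cd\,n^{-1/3}\sum T_f\Big).$$
Finally $\|T\|\le\eta(d)^{1/2}\sum T_f$, and the theorem follows. $\square$

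## 5. The Heegner point.

We prove the four assertions of Theorem 1.6.

### 5.1 Rank one and individual components.

The point $y$ is defined over $\mathbf Q(i)$, and $w_{N^2}y=\bar y$. So $y_f$ is rational for $f\in\mathcal F$.

Let $y^0$ be the corresponding Heegner point of discriminant $-4$. Then $T_2y^0=y^0+2y$, so $y_f=\frac12(a_2(f)-1)\,y^0_f$.

The Gross–Zagier formula ([Gross-Zagier 86], and [Cai-Shu-Tian 14] for even discriminant) states that $|y_f^0|^2$ is an absolute constant times
$$L'(f,1)\,L(f\otimes\chi_{-4},1)/\|f\|^2 ,$$
where $\|f\|$ is the Petersson norm on $X_0(N^2)$.

If $y_f\neq0$, then $L'(f,1)\neq0$. The abelian variety attached to $f$ then has rank equal to its dimension [Kolyvagin-Logachev 90]. This proves 1.

The numerator is $O_\epsilon(N^{1+\epsilon})$ by convexity, and $\|f\|^2\gg_\epsilon N^{2-\epsilon}$ by [Hoffstein-Lockhart 94]. This proves 2.

### 5.2 The total height.

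Let $\chi$ be a nontrivial character of $W/w_N$, and put $Y_\chi=\sum_{w\in W}\chi(w)\,wy$. We claim that
$$|Y_\chi|^2\ge2^r(\log N-c).\tag{3}$$

**First step: the fibres.** Work on a desingularization over $\mathbf Z[i]$ of the model of [Katz-Mazur]. It is smooth away from $N$.

Above $p\mid N$, each $wy$ reduces to an ordinary point whose subgroup has étale or multiplicative $p$-part. These are smooth points on two irreducible components. Both components are stable under $w_{q^2}$ for $q\neq p$, and $\chi(w_{q^2})=-1$ for some such $q$.

Hence $Y_\chi$ has degree zero on every vertical component. Its height is the negative of its self-intersection, computed with a harmonic Green function.

**Second step: finite places.** Put $t=j-j(E_0)$ and $t^*=j\circ w_{N^2}-j(E_0)$. Both functions vanish simply at every $wy$, and both are regular along these sections. The contribution of $wy$ to the height at a finite place $v$ is
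$$\big((\mathrm{div}\,t-\chi(w)Y_\chi)\cdot wy\big)_v .$$
The first divisor is effective near $wy$ and does not contain it, so this number is nonnegative. The same is true with $t^*$ in place of $t$. The contribution is therefore at least $\log^+|(t^*/t)(wy)|_v$.

The isogeny represented by $wy$ is an endomorphism $\beta$ of $E_0$ of norm $N^2$, coprime to $\bar\beta$. Since $dj/d\tau$ has weight two,
$$(t^*/t)(wy)=\pm(\beta/\bar\beta)^{\pm1}.$$
The finite places thus contribute at least $\log N$ for each $w$.

**Third step: the infinite place.** The discs $|t|<1$ around the $wy$ are disjoint, and isometric to a fixed hyperbolic domain. Let $\nu$ be the sum of their boundary circle measures, with signs $\chi(w)$.

Subtract $\chi(w)\log^+(1/|t|)$ from the Green function on each disc. What remains is the potential of $\nu$. The archimedean contribution is therefore the negative of the energy of $\nu$.

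The measure $\nu$ has total mass zero. The trace inequality on the discs and Selberg's bound $\lambda_1\ge3/16$ give
$$\Big|\int u\,d\nu\Big|^2\ll2^r\int|\nabla u|^2 .$$
So the energy is $O(2^r)$, which proves (3).

**Fourth step: old forms.** Sum (3) over the $2^{r-1}-1$ characters, and divide by $4^r$. The $w_N$-invariant part of $[y]$ has squared norm at least $\frac38(\log N-c)$.

The $p$-old part lies in the trivial and Steinberg isotypic components for $\mathrm{GL}_2(\mathbf F_p)$. In the Steinberg representation, the plane fixed by the split torus is spanned by two Borel-fixed unit vectors with inner product $-1/p$.

The two Borel subgroups give the degeneracy maps $\pi_1,\pi_2$ to $X_0(N^2/p)$, of degree $p$. Using Lemma 3.3(2), we obtain
$$|[y]_{p\text{-old}}|^2\le\frac2p\big(|[\pi_1y]|^2+|[\pi_2y]|^2\big)\ll\frac{\log N}p .$$
Summing over $p\mid N$ proves 3.

### 5.3 The mass near the cusps.

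Let $\mathcal E(\tau,s)$ be the Eisenstein series of level one, and put $\delta=1/\log N$. Then $\log^+|j|\ll\mathcal E(\tau,1+\delta)$.

Rankin–Selberg unfolding (see [Nelson-Pitale-Saha 14]) gives
$$\int\mathcal E(\tau,s)\,d\mu_f=\frac{\Gamma(s+1)}{(4\pi)^{s+1}}\,B(s)\,\frac{\zeta(s)L(s,\mathrm{Ad}f)}{\zeta(2s)},$$
with the Euler factors at $N$ omitted. The factor $B(s)=\sum b_mm^{-s}$ has $b_m\ge0$. Its indices $m$ are Fourier frequencies at the cusps, so $m\ge N^{-2}$. Hence $B(1+\delta)\le N^{2\delta}B(1)\ll B(1)$.

Since $f$ has no CM, $L(s,\mathrm{Ad}f)$ has no zero within $1/(c\log N)$ of $1$. This follows from the standard zero-free region and the appendix to [Hoffstein-Lockhart 94]. The Hadamard product then gives $L'/L\ll\log N$ on $[1,2]$, and the omitted factors satisfy the same bound. Thus $L(1+\delta,\mathrm{Ad}f)\ll L(1,\mathrm{Ad}f)$.

The integral has residue $3/\pi$ at $s=1$. Its value at $1+\delta$ is consequently $O(1/\delta)$, which proves 4. $\square$

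## 6. Height bounds.

We prove Proposition 1.7. Replace $x$ by the point given by Theorem 1.5. By the isogeny theorem [Masser-Wüstholz 90], the original height is $O_d(1+h(x))$, so it suffices to bound the new one.

Suppose that $h(x)\ge n^c$ with $c$ large, and put $\mathfrak h=\mathfrak h(x)$.

### 6.1 The curve $X_0(p)$.

The winding quotient has finitely many rational points [Merel 96]. Its dimension is $\gg p^{1/6}$ [Parent 99, Theorem 1.6 and Proposition 1.7].

Take $T_f=1$ for the forms in this quotient and $T_f=0$ otherwise. Since $D$ is rational, $\sum T_f|D_f|^2=0$. For large $p$ this contradicts Theorem 1.5.

### 6.2 The curve $X_N$.

Let $C=X_0(N^2)$, with genus $g'$ and degree $n'\ge n$ over the $j$-line. Assume $r\ge3$.

**First step: aligning the two points.** By Theorem 1.6(2,3), Theorem 1.5 applies with $T_f=|y_f|^2$ on $\mathcal F$ and $T_f=0$ elsewhere. It gives
$$\sum_{f\in\mathcal F}|y_f|^2|D_f|^2\ge\tfrac14d^{-4}\,\mathfrak h\log N .$$

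By 4.1, for each $f\in\mathcal F$ there is an element $t_f\in\mathrm{Hom}_{\mathbf Q}(J_0(N^2),J)\otimes\mathbf R$ which is an isometry between the $f$-parts and is zero on the other parts. It commutes with $W$. By Theorem 1.6(1), the vectors $t_fy_f$ and $D_f$ are collinear.

Choose $t=\sum c_ft_f$, with $\sum c_f^2=1$ and $c_f$ proportional to $\langle t_fy_f,D_f\rangle$. Since $t[y]$ is rational,
$$\langle t[y],[x]\rangle=\frac1d\langle t[y],D\rangle\ge\frac{\sqrt{\mathfrak h\log N}}{2d^3},\qquad|t[y]|^2\ll N^{-1/2}.\tag{4}$$

Let $\Theta_t$ be the quadratic bundle on $C$ with height $|t[z]|^2$. It has degree $2$ and curvature $2\sum c_f^2\mu_f$. Lemma 3.3(1) and Theorem 1.6(4) give
$$\Theta_t\cdot H\ll\log N.\tag{5}$$

**Second step: the bundle.** Put $\alpha=10d^3\sqrt{\mathfrak h/\log N}$. On $C\times X$, let $A$ be the quadratic bundle with height $|\alpha\,t[z]-[x']|^2$ at $(z,x')$. Set
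$$B=(2g-6)H_2/n,\qquad V=A-B=\alpha^2\Theta_t-2\alpha P+(\Theta-B),$$
where $P$ has height $\langle t[z],[x']\rangle$. Numerically,
$$V\equiv2\alpha^2F_1+6F_2-2\alpha P,\qquad P^2=-2,\qquad V^2=16\alpha^2 .$$

For a curve $Z$ of positive degrees $a,b$, inequality (1) gives
$$(V-F_2)\cdot Z\ge2\alpha^2a+5b-4\alpha\sqrt{a(b+g')}\ge(\alpha^2-4\alpha\sqrt{g'})\,a+b>0 .$$
The class $V-F_2$ is also positive on the fibres and has positive square. So it is ample.

**Third step: the arithmetic intersection number.** Since $H^2=0$, we have $A^3-3A^2B=V^3$.

Take the Deligne pairing along $X$ of the Poincaré bundle on $J\times X$ with itself. It is multiplied by $4$ under doubling on $J$, and by Faltings–Hriljac its height is $-|\cdot|^2$. It is therefore the negative of the Néron–Tate bundle. Pulling back to $C$ gives $\Theta_t\cdot P^2=-\Theta_t^2$.

The terms of degrees $6$ and $5$ in $\alpha$ vanish in $V^3$. The bounds of 3.4 control those of degree at most $3$. Since $\Theta_t^2\ge0$,
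$$V^3=(18-12)\,\alpha^4\,\Theta_t^2+O(\alpha^3N^{O(1)})\ge-\alpha^3N^{O(1)}.\tag{6}$$

**Fourth step: small points.** Compute $\Theta_t\cdot kH$ with the section $j^k-1$. Its norm is at most $2$ at infinity and at most $1$ elsewhere. By (5), the mean of $|t[z]|^2$ over its $kn'$ zeros is $O(\log N/n')$.

Letting $k$ grow gives infinitely many $z$ satisfying a bound of this size. Pair them with the points of $X$ whose $j$-invariants are roots of unity. Hypothesis 3 of Proposition 3.5 then holds with
$$\mu\ll\alpha^2\log N/n'+\alpha\log N.\tag{7}$$

**Fifth step: the translates.** Let $w$ run through representatives of $W/w_N$. The $s=2^{r-1}$ points $(wy,wx)$ have distinct second coordinates. They have the same $V$-height, because $t$ commutes with $W$.

Lemma 3.3(3) gives $|[x]|^2\le(2g+\frac12)\mathfrak h$. Together with (4), this shows that for large $N$
$$h_V(wy,wx)\le\big(\tfrac12-10+6+\tfrac12\big)\mathfrak h=-3\mathfrak h .$$

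We have $R(wy)\ll\log N$ and $R(wx)\ll n\mathfrak h$. For a large absolute constant $c_1$, put
$$\tau_1=\frac{\mathfrak h}{c_1\log N},\qquad\tau_2=\frac1{c_1n}.$$
Then $\tau_1R(wy)+\tau_2R(wx)\le\mathfrak h$. Also $\tau_1<2\alpha^2$ and $s\tau_2<1$. Finally $\delta\ll\alpha^2+g$, so the term $c\delta$ is at most $\mathfrak h$ once $N$ is large in terms of $d$.

Proposition 3.5 therefore applies with $\mathcal N=0$ and $\Gamma=\mathfrak h$. By (6) and (7),
$$\frac{2^{r-1}\,\mathfrak h^2}{n\log N}\ll\frac{\alpha^4\log N}{n'}+\alpha^3N^{O(1)}\ll\frac{d^{12}\,\mathfrak h^2}{n\log N}.$$
The last inequality holds because $\mathfrak h$ exceeds a large fixed power of $N$.

Hence $2^r\ll d^{12}$, with an absolute implied constant. This is false for a suitable $r=O(\log2d)$, and Proposition 1.7 is proved. $\square$
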